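\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{\mathbb R}
\def\cL{\mathcal L}
\def\cE{\mathcal E}
\def\om{\omega}
\def\Om{\Omega}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sign}{sign}
\numberwithin{equation}{section}

\title{The Minkowski inequality for arbitrary closed surfaces via height functions, and consequences for Sobolev inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\thefootnote}{}
\footnotetext{2020 \emph{Mathematics Subject Classification}: 53A05, 26D15, 46E35, 52A39.}
\footnotetext{\emph{Key words and phrases}: Minkowski inequality, mean convex surfaces, Michael--Simon inequality, Gagliardo--Nirenberg inequalities, sharp constants, mixed volumes.}
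\renewcommand{\thefootnote}{\arabic{footnote}}

\begin{abstract}
We prove that every closed surface $\Sigma$ immersed in $\R^3$ satisfies $\int_\Sigma|H|\geq\sqrt{16\pi|\Sigma|}$, with equality only for round spheres. In particular, Minkowski's inequality holds for all mean convex domains of $\R^3$, whatever their topology. The result is valid for every smooth, uniformly convex norm. It gives the optimal coefficient of the curvature term in the Michael--Simon Sobolev inequality on surfaces, and in the associated Gagliardo--Nirenberg (GN) and logarithmic Sobolev inequalities. The proof rests on a differential inequality for the critical values of the height functions, which also yields the diameter bound conjectured by Topping. In every dimension, the method gives the last Alexandrov--Fenchel inequality for $(n-1)$-convex domains of $\R^{n+1}$ with vanishing first Betti number.
\end{abstract}

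\section{Introduction}
In \cite{Ng}, Nguyen adapts the mass transportation argument of Cordero-Erausquin, Nazaret and Villani \cite{CNV} to a half space with the weight $x_n^a$, and finds the best constants in the Sobolev, GN and logarithmic Sobolev inequalities for an arbitrary norm. The weight adds one term to the divergence of the transport map, and this term is absorbed by the arithmetic-geometric inequality. On a curved surface the additional term is the mean curvature, and the corresponding Sobolev inequality is that of Michael and Simon \cite{MS} and Allard \cite{All}. For a surface $\Sigma\subset\R^3$ with mean curvature $H$ (the sum of the principal curvatures), Brendle's theorem \cite{Br} implies
\begin{equation}\label{eq:Brendle}
2\sqrt\pi\,\|f\|_{L^2(\Sigma)}\leq\int_\Sigma|\nabla f|\,dA+\int_\Sigma|Hf|\,dA,\qquad f\in C_c^\infty(\Sigma).
\end{equation}
See \cite{Cas,BE} for mass transportation in this setting, \cite{HX} for codimensions up to four, and \cite{CM} for the sharp $L^2$ inequality.

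Discs show that the coefficient of the gradient in \eqref{eq:Brendle} is optimal. The curvature term is a different matter: for $f=1$ on a round sphere, the right hand side is twice the left hand side. Finding its optimal coefficient includes the following well known problem. Does every closed surface satisfy
\begin{equation}\label{eq:Mink}
\int_\Sigma|H|\,dA\geq\sqrt{16\pi|\Sigma|}\ ?
\end{equation}

For convex surfaces, \eqref{eq:Mink} is Minkowski's inequality of 1903 \cite{Min}. Inverse mean curvature flow extends it to mean convex surfaces ($H\geq0$) which are star-shaped (Guan and Li \cite{GL}) or outward minimizing (Huisken, see \cite{FS}). Agostiniani, Fogagnolo and Mazzieri \cite{AFM} proved it for every embedded surface, but with $|\Sigma|$ replaced by the area of the outward minimizing hull, which may be much smaller. Dalphin, Henrot, Masnou and Takahashi \cite{DHMT} proved \eqref{eq:Mink} for spheres of revolution, showed that the absolute value cannot be dropped, and raised the general question. Nearly spherical surfaces are studied in \cite{Gl,CEK}, and Chang and Wang \cite{CW} obtained higher order versions with non-optimal constants by mass transportation. To our knowledge, \eqref{eq:Mink} has remained open even for embedded mean convex surfaces.

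The purpose of this paper is to prove \eqref{eq:Mink} with no assumption on $\Sigma$, and to deduce the corresponding functional inequalities. As in \cite{CNV,Ng}, the argument does not require the Euclidean norm.

Let $\|\cdot\|$ be a norm on $\R^3$, let $B$ be its unit ball, and let $F=\|\cdot\|_*$ be the dual norm. We assume that $F$ is smooth on $\R^3\setminus\{0\}$ and that, for $u\in S^2$, the restriction $A(u)$ of $D^2F(u)$ to $u^\perp$ is positive definite. A \emph{surface} is a smooth two dimensional manifold $\Sigma$ with a smooth immersion $x:\Sigma\to\R^3$. It need not be embedded or orientable. If $\nu$ is a local unit normal, we put
$$\om=F(\nu),\qquad H=\tr\big(A(\nu)\,d\nu\big).$$
Changing $\nu$ into $-\nu$ preserves $\om$ and changes the sign of $H$. For the Euclidean norm, $\om=1$ and $H$ is the usual mean curvature. On $\partial B$ with its outer normal, $H=2$ and $\int\om\,dA=3\vol(B)$.

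\begin{theorem}\label{thm:main}
For every closed surface $\Sigma$,
\begin{equation}\label{eq:main}
\left(\int_\Sigma|H|\,\om\,dA\right)^2\geq12\vol(B)\int_\Sigma\om\,dA .
\end{equation}
Equality holds if and only if $x$ is a diffeomorphism onto $x_0+r\,\partial B$ for some $x_0\in\R^3$ and $r>0$.
\end{theorem}

For the Euclidean norm this is \eqref{eq:Mink}. For other norms, the star-shaped mean convex case and the outward minimizing case are due to Xia \cite{Xia} and to Xia and Yin \cite{XY}.

To state the functional form, let $\|v\|_\Pi$ be $|v|$ times the area of the orthogonal projection of $B$ onto $v^\perp$. In the Euclidean case, $\|v\|_\Pi=\pi|v|$.

\begin{theorem}\label{thm:Sob}
Let $\Sigma$ be a surface without boundary. For every $f\in C_c^\infty(\Sigma)$,
\begin{equation}\label{eq:Sob}
\left(12\vol(B)\int_\Sigma f^2\om\,dA\right)^{\frac12}\leq\int_\Sigma|Hf|\,\om\,dA+c_B\int_\Sigma\|\nu\times\nabla f\|_\Pi\,dA,
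\end{equation}
where $c_B=1$ for the Euclidean norm and $c_B=\frac32$ otherwise. In the Euclidean case this reads
\begin{equation}\label{eq:SobE}
4\sqrt\pi\,\|f\|_{L^2(\Sigma)}\leq\int_\Sigma|Hf|\,dA+\pi\int_\Sigma|\nabla f|\,dA .
\end{equation}
The coefficient of the curvature term is optimal, since equality holds for constant functions on $\partial B$.
\end{theorem}

We do not claim that the coefficient of the gradient in \eqref{eq:SobE} is optimal. Small discs show that the best one lies between $2$ and $\pi$. The GN and logarithmic Sobolev inequalities which follow from \eqref{eq:SobE} are given in Proposition~\ref{prop:GN}.

An intermediate step of the proof has its own interest. We write $V$ for the mixed volume in $\R^3$.

\begin{proposition}\label{prop:width}
Let $\Sigma$ be a closed connected surface and let $K$ be the convex hull of $x(\Sigma)$. Then $\int_\Sigma|H|\,\om\,dA\geq6V(K,B,B)$. For the Euclidean norm, if $w(K)$ denotes the mean width,
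\begin{equation}\label{eq:Topping}
\int_\Sigma|H|\,dA\geq4\pi\,w(K)>2\pi\diam(K).
\end{equation}
\end{proposition}

The inequality between the two ends of \eqref{eq:Topping} is the optimal bound on the extrinsic diameter conjectured by Topping; see \cite{To1,To2,Miu}. Long thin tubes show that $2\pi$ cannot be improved.

Our argument does not prove the Minkowski inequality for hypersurfaces of dimension $n\geq3$. What it gives in higher dimensions is another member of the Alexandrov--Fenchel family. Let $E_j$ be the $j$-th elementary symmetric function of the Euclidean principal curvatures, normalized so that $E_j=1$ on the unit sphere.

\begin{theorem}\label{thm:AF}
Let $n\geq2$ and let $\Om\subset\R^{n+1}$ be a bounded connected open set with smooth boundary. Assume that $E_1,\dots,E_{n-1}\geq0$ on $\partial\Om$ and that $H_1(\Om;\R)=0$. Then
\begin{equation}\label{eq:AF}
\left(\int_{\partial\Om}E_{n-1}\,dA\right)^2\geq|S^n|\int_{\partial\Om}E_{n-2}\,dA,
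\end{equation}
with equality for balls.
\end{theorem}

This was proved in \cite{GL} for star-shaped domains.

Let us describe the method. We transport the measure $|H|\,dA$ to the sphere by the Gauss map, and call $\lambda$ its image. Twice the area is then at most $\int h_K\,d\lambda$, where $h_K$ is the support function of the convex hull. If $\Sigma$ is convex and the norm is Euclidean, then $\lambda=(\Delta+2)h_K$, and \eqref{eq:Mink} follows from the Poincar\'e inequality on $S^2$. This is the classical proof of Hurwitz. For a general surface we replace $h_K(\xi)$ by the sum $p(\xi)$ of the local maxima of the height function $x\cdot\xi$, minus the sum of the saddle values at which two components of a superlevel set merge. The main observation is that
$$p\geq h_K\qquad\text{and}\qquad(\Delta+2)p\leq\lambda .$$
We then find a function $g$ between $h_K$ and $p$ with $0\leq(\Delta+2)g\leq\lambda$. Hurwitz's argument applies to $g$, and the rest of $\lambda$ is controlled by the circumradius of $K$.

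The difference $p-h_K$ is the total length of the finite bars in the zero dimensional persistence diagram of the height function. Cohen-Steiner and Edelsbrunner \cite{CSE} used persistence diagrams of height functions to compare the total mean curvatures of nearby surfaces. The signed sum over all critical points with a given outer normal, which suffices for Theorem~\ref{thm:AF}, is the familiar additive extension of the support function. Our analysis of one parameter families of functions follows Cerf \cite{Ce}.

We now recall the facts about mixed volumes that we need; see \cite[Chapters 5, 7, 8]{Sch}. Convex bodies are allowed to have empty interior. Functions on $S^2$ are extended to be positively $1$-homogeneous, and $D^2g(u)$ is regarded as an operator on $u^\perp$. The operator
$$\cL g=\tr\big(\cof(A)\,D^2g\big)$$
is elliptic and symmetric on $S^2$. It equals $\Delta+2$ in the Euclidean case. The mixed volume extends multilinearly from support functions to their differences, hence to smooth functions, and
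\begin{equation}\label{eq:mixed}
V(f,g,B)=\frac16\int_{S^2}f\,\cL g,\qquad V(f,L,L)=\frac13\int_{S^2}f\,dS_L,
\end{equation}
where $S_L$ is the surface area measure of $L$. By Minkowski's existence theorem, every finite measure on $S^2$ with barycenter $0$ which is not carried by a great circle is of the form $S_L$.

For a convex body $M$, put
$$\cE_M(f,g)=V(f,B,M)V(g,B,M)-V(f,g,M)V(B,B,M).$$
The Alexandrov--Fenchel inequality says that $\cE_M(f,f)\geq0$ when $f$ is a support function. The same then holds for every smooth $f$, because $\cE_M(f,f)$ is unchanged when $f$ is replaced by $f+tF$, which is a support function for large $t$. If $L$ is a convex body, $\cE_M(h_L,h_L)\leq V(L,B,M)^2$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
V(f,L,M)V(B,B,M)\leq V(L,B,M)\Big(V(f,B,M)+\cE_M(f,f)^{\frac12}\Big).
\end{equation}
Letting $f$ tend to $h_K$ through smooth support functions, we obtain Fenchel's inequality
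\begin{equation}\label{eq:Fenchel}
V(K,L,M)V(B,B,M)\leq2\,V(K,B,M)V(L,B,M).
\end{equation}

The paper has three further sections. Section~2 contains the proofs of Theorem~\ref{thm:main} and Proposition~\ref{prop:width}; we work there with surfaces with boundary. In Section~3 we deduce Theorem~\ref{thm:Sob} and the GN and logarithmic Sobolev inequalities. Section~4 contains the proof of Theorem~\ref{thm:AF}.

\section{Proof of Theorem~\ref{thm:main} and Proposition~\ref{prop:width}}
In this section $\Sigma$ is a compact connected surface, possibly with boundary, unless otherwise stated, and $K$ is the convex hull of $x(\Sigma)$. Along $\partial\Sigma$, let $s$ be the arclength, $\tau$ the unit tangent and $\eta$ the outer unit conormal. Put
$$u_\theta=\cos\theta\,\eta+\sin\theta\,\nu,\qquad F_\theta=F(u_\theta),\qquad \rho_\theta=F_\theta+F_\theta''=A(u_\theta)u_\theta'\cdot u_\theta'>0,$$
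where primes are derivatives in $\theta$. We define two nonnegative measures on $S^2$ by
\begin{align*}
\int\varphi\,d\lambda_0&=\int_\Sigma\big(H_+\,\varphi(\nu)+H_-\,\varphi(-\nu)\big)\,dA,\\
\int\varphi\,d\lambda_1&=\int_{\partial\Sigma}\int_{-\pi/2}^{\pi/2}\varphi(u_\theta)\,\rho_\theta\,d\theta\,ds,
\end{align*}
with $H_\pm=\max(\pm H,0)$. They do not depend on the choice of $\nu$. Since $F$ is even and $F_\theta$ is the support function of the projection of $B$ onto $\tau^\perp$,
\begin{equation}\label{eq:mass}
\int F\,d\lambda_0=\int_\Sigma|H|\,\om\,dA,\qquad\int F\,d\lambda_1=\int_{\partial\Sigma}\|\tau\|_\Pi\,ds .
\end{equation}

The vector field $F(\nu)\,x-(x\cdot\nu)\nabla F(\nu)$ is tangent to $\Sigma$. Since $d\nu$ is symmetric, its divergence is $2\om-H\,x\cdot\nu$. Moreover
$$\int_{-\pi/2}^{\pi/2}u_\theta\,\rho_\theta\,d\theta=\Big[F_\theta'u_\theta-F_\theta u_\theta'\Big]_{-\pi/2}^{\pi/2}=2\big(F(\nu)\,\eta-(\nabla F(\nu)\cdot\eta)\,\nu\big).$$
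The divergence theorem and the inequality $x\cdot u\leq h_K(u)$ therefore give, for every choice of the origin,
\begin{equation}\label{eq:area}
\begin{split}
2\int_\Sigma\om\,dA&=\int_\Sigma H\,x\cdot\nu\,dA+\frac12\int_{\partial\Sigma}\int_{-\pi/2}^{\pi/2}x\cdot u_\theta\,\rho_\theta\,d\theta\,ds\\
&\leq\int h_K\,d\lambda_0+\frac12\int h_K\,d\lambda_1 .
\end{split}
\end{equation}

The following lemma is the heart of the proof.

\begin{lemma}\label{lem:central}
The immersions of $\Sigma$ with the following property are dense in the $C^2$ topology. For every $\eps>0$ there are $p_\eps\in C^\infty(S^2)$ and a function $e_\eps\geq0$ with $\int_{S^2}e_\eps\leq\eps$ such that
\begin{equation}\label{eq:central}
p_\eps>h_K\qquad\text{and}\qquad\cL p_\eps\leq\lambda_0+\lambda_1+e_\eps\quad\text{as measures.}
\end{equation}
\end{lemma}

\begin{proof}
For $\xi\in\R^3\setminus\{0\}$ let $f_\xi=x\cdot\xi$. By a critical point of $f_\xi$ we mean an interior critical point, or a critical point of the restriction to $\partial\Sigma$. It is \emph{nondegenerate} if the corresponding Hessian is invertible and, in the boundary case, $\xi\cdot\eta\neq0$. We call $\xi$ \emph{good} if all critical points of $f_\xi$ are nondegenerate and have distinct values. This is an open condition. We call $\xi$ \emph{exceptional} if some level of $f_\xi$ contains three critical points, or two critical points one of which is degenerate.

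\medskip
\noindent\emph{Step 1: choice of the immersion.} Realize $\Sigma$ as a real analytic submanifold, with analytic boundary, of some $\R^k$. By density we may assume that $x$ is analytic. Replace $x$ by $x+P|_\Sigma$, where $P:\R^k\to\R^3$ is a small polynomial map of degree at most $9$. For fixed $\xi\in S^2$, varying $P$ produces arbitrary variations of the $2$-jets of $f_\xi$ at any three distinct points. To be critical imposes on a point as many conditions as it has degrees of freedom, namely two in the interior and one on the boundary. A degeneracy, or an equality between two values, imposes at least one more independent condition. By the parametric transversality theorem, for almost every $P$ the directions of $S^2$ which are not good lie in a countable union of curves and points, and the exceptional directions form a countable set. We fix such a $P$.

We shall use two consequences of analyticity \cite{BM}. Each $f_\xi$ has finitely many critical values. The set of directions which are not good is subanalytic, so the cone over it meets each compact segment of $\R^3\setminus\{0\}$ in a finite union of points and intervals.

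\medskip
\noindent\emph{Step 2: the function $p$.} Let $\xi$ be good and let $\beta_\xi(a)$ be the number of components of $\{f_\xi\geq a\}$. When $a$ decreases past the value of a critical point $y$, this number increases by an integer $n(y)$. By Morse theory on a surface with boundary there are three possibilities.
\begin{itemize}
\item If $y$ is a local maximum of $f_\xi$ on $\Sigma$, then $n(y)=1$.
\item If $y$ is an interior saddle, or a local minimum of $f_\xi|_{\partial\Sigma}$ with $\xi\cdot\eta>0$, then a $1$-handle is attached. We have $n(y)=-1$ if it joins two different components, and $n(y)=0$ otherwise.
\item In all other cases $n(y)=0$.
\end{itemize}
Define
$$p(\xi)=\sum_y n(y)\,f_\xi(y).$$
Since $\Sigma$ is connected, $\sum_yn(y)=1$, and therefore
\begin{equation}\label{eq:pgeqh}
p(\xi)=\min f_\xi+\int_{\min f_\xi}^{\max f_\xi}\beta_\xi(a)\,da\geq\max f_\xi=h_K(\xi).
\end{equation}

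Near a good $\xi$ the critical points $y(\xi)$ move smoothly and the integers $n(y)$ are constant. The function $h_y(\xi)=x(y(\xi))\cdot\xi$ has gradient $x(y(\xi))$. So $p$ is smooth on the good set. We denote by $Q=\sum_yn(y)D^2h_y$ its Hessian there, and we compute the terms of this sum for $|\xi|=1$.

If $y$ is an interior point, choose the normal with $\nu(y)=\xi$. Then $D^2h_y=(d\nu)^{-1}$ and $\cL h_y=H/\det d\nu$. When $n(y)\neq0$ we have $n(y)=\sign\det d\nu$. Hence
$$n(y)\,\cL h_y\leq\frac{H_+}{|\det d\nu|}.$$
If $y\in\partial\Sigma$ and $n(y)\neq0$, then $\xi=u_\theta$ with $|\theta|<\pi/2$. Put $\kappa=-\xi\cdot\partial_s\tau$. Then $D^2h_y=\kappa^{-1}\tau\otimes\tau$ and $n(y)=\sign\kappa$. Hence
$$n(y)\,\cL h_y=\frac{\rho_\theta}{|\kappa|}.$$
The denominators are the Jacobians of the maps $y\mapsto\nu(y)$ and $(s,\theta)\mapsto u_\theta$. By the area formula,
\begin{equation}\label{eq:pointwise}
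\tr\big(\cof(A)\,Q\big)\leq\lambda_0+\lambda_1\quad\text{as measures on }S^2.
\end{equation}
The same formula shows that $p$ and $Q$ are integrable on $S^2$, because $h_y$ and $D^2h_y$, multiplied by the corresponding Jacobian, are bounded.

\medskip
\noindent\emph{Step 3: the singular part of $D^2p$ is nonpositive.} We claim that for every vector $v\neq0$,
\begin{equation}\label{eq:distribution}
\partial_v^2p\leq Qv\cdot v\quad\text{in the sense of distributions on }\R^3\setminus\{0\}.
\end{equation}
By Step 1, almost every line $\xi(t)=\xi_0+tv$ avoids the origin and the exceptional vectors, and $\xi(t)$ is good except for a locally finite set of $t$. Moreover $Q$ is locally integrable along almost every such line. By Fubini's theorem, it suffices to show that at a parameter $t_0$ which is not good, the function $p(\xi(t))$ extends continuously, and its derivative
$$\frac{d}{dt}\,p(\xi(t))=\sum_yn(y)\,x(y)\cdot v$$
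has a nonpositive jump. The number of terms is constant on each side of $t_0$.

Let $a$ be a critical value of $f_{\xi(t_0)}$, and let $b>0$ be small. For $t$ near $t_0$ the values $a\pm b$ are regular, so $\beta_{\xi(t)}(a\pm b)$ does not depend on $t$. Consequently the sum $N_a$ of the $n(y)$, over the critical points with value in $(a-b,a+b)$, is the same on both sides of $t_0$. As $t\to t_0$, these points accumulate only at critical points of $f_{\xi(t_0)}$ on the level $a$. We study their contribution to $p$. Since $\xi(t_0)$ is not exceptional, there are two cases.

(i) \emph{The level $a$ contains a single critical point $c$.} Then the contributions to $p$ and to its derivative tend to $N_a\,a$ and $N_a\,x(c)\cdot v$ from both sides. There is no jump.

(ii) \emph{The level $a$ contains two nondegenerate critical points $y,z$.} Their values $h_y(t)$, $h_z(t)$ are smooth across $t_0$, and their Morse types do not change. If at most one of them is a $1$-handle, or if both are and $N_a\in\{0,-2\}$, then $n(y)$ and $n(z)$ are constant, and the contribution is smooth.

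There remains the case of two $1$-handles with $N_a=-1$. They are attached disjointly to the set $Y_t=\{f_{\xi(t)}\geq a+b\}$. This set moves by an isotopy, and the feet of the handles move continuously. Call a handle \emph{linking} if its two feet lie in different components of $Y_t$. This property does not depend on $t$. If the higher handle is linking, it has $n=-1$, and so the lower one has $n=0$. If the higher handle is not linking, it has $n=0$, and so the lower one is linking and has $n=-1$. In both situations the contribution is
$$-\max\big\{h_w(t)\ :\ w\in\{y,z\}\text{ is linking}\big\}.$$
This function is continuous, and its derivative has a nonpositive jump. Summing over $a$ proves \eqref{eq:distribution}.

\medskip
\noindent\emph{Step 4: regularization.} Let $\chi_j$ be a smooth nonnegative approximate identity on $SO(3)$, and put
$$p_j(\xi)=\int p(O\xi)\,\chi_j(O)\,dO,\qquad Q_j(\xi)=\int O^{T}Q(O\xi)\,O\,\chi_j(O)\,dO .$$
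These are smooth, and $Q_j\to Q$ in $L^1(S^2)$. By \eqref{eq:distribution}, $D^2p_j\leq Q_j$. Since $\cof(A)$ is positive definite, \eqref{eq:pointwise} gives
$$\cL p_j\leq\lambda_0+\lambda_1+C|Q_j-Q|,$$
where $C$ depends only on the norm. By \eqref{eq:pgeqh} there are numbers $r_j\downarrow0$ with $p_j+r_jF>h_K$. For large $j$, the function $p_j+r_jF$ satisfies \eqref{eq:central}.
\end{proof}

The second lemma no longer involves the surface.

\begin{lemma}\label{lem:sphere}
Let $K$ be a convex body, translated so that $K\subset RB$ with $R$ as small as possible. Let $\lambda$ be a finite nonnegative measure on $S^2$. Assume that there is $p\in C^\infty(S^2)$ with $p>h_K$ and $\cL p\leq\lambda$. Then
\begin{equation}\label{eq:sphere}
\int h_K\,d\lambda\leq\frac1{6\vol(B)}\left(\int F\,d\lambda\right)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Adding to $\lambda$ an arbitrarily small multiple of the spherical measure, we may assume that there is a smooth function $\ell$ with $\max(\cL p,0)\leq\ell\leq\lambda$. Choose a smooth support function $h$ with $h_K\leq h<p$, and consider on $S^2$ the equation
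$$\cL g=\ell\,\frac{g-h}{p-h}.$$
The function $h$ is a subsolution, since $\cL h\geq0$, and $p$ is a supersolution, since $\cL p\leq\ell$. Monotone iteration \cite{Sat} produces a smooth solution with $h\leq g\leq p$. Thus
\begin{equation}\label{eq:g}
g\geq h_K,\qquad0\leq\cL g\leq\lambda .
\end{equation}
Define $m$, $r$ and $\delta\geq0$ by
$$m=\frac{\int F\,d\lambda}{6\vol(B)},\qquad r=\frac{V(g,B,B)}{\vol(B)},\qquad\delta^2=r^2-\frac{V(g,g,B)}{\vol(B)}=\frac{\cE_B(g,g)}{\vol(B)^2}.$$
By \eqref{eq:mixed} and \eqref{eq:g}, $0\leq r\leq m$. We claim that
\begin{equation}\label{eq:radius}
R\leq2(r+\delta).
\end{equation}
Let $L$ be a convex body with nonempty interior. From $h_K\leq g$ and \eqref{eq:CS} with $M=B$,
$$V(K,L,B)\leq V(g,L,B)\leq(r+\delta)\,V(L,B,B).$$
Inserting this in \eqref{eq:Fenchel} with $M=L$, and dividing by $V(B,B,L)$, we find
$$V(K,L,L)\leq2(r+\delta)\,V(B,L,L).$$
By \eqref{eq:mixed}, Minkowski's existence theorem and approximation,
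$$\int h_K\,d\sigma\leq2(r+\delta)\int F\,d\sigma$$
for every finite nonnegative measure $\sigma$ with barycenter $0$. On the other hand, the minimax theorem gives
$$R=\min_{c\in\R^3}\max_{u\in S^2}\frac{h_K(u)-c\cdot u}{F(u)}=\max\left\{\int h_K\,d\sigma\ :\ \sigma\geq0,\ \int F\,d\sigma=1,\ \int u\,d\sigma=0\right\}.$$
This proves \eqref{eq:radius}.

Now split $\lambda$ into the two nonnegative measures $\cL g$ and $\lambda-\cL g$. We use $h_K\leq g$ against the first one and $h_K\leq RF$ against the second one. This yields
\begin{align*}
\frac{\int h_K\,d\lambda}{6\vol(B)}&\leq r^2-\delta^2+R\,(m-r)\\
&\leq r^2-\delta^2+2(r+\delta)(m-r)=m^2-(m-r-\delta)^2\leq m^2,
\end{align*}
which is \eqref{eq:sphere}.
\end{proof}

Combining the two lemmas, we obtain \eqref{eq:main} together with its extension to surfaces with boundary.

\begin{proposition}\label{prop:boundary}
For every compact surface $\Sigma$, connected or not,
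\begin{equation}\label{eq:boundary}
\left(12\vol(B)\int_\Sigma\om\,dA\right)^{\frac12}\leq\int_\Sigma|H|\,\om\,dA+c_B\int_{\partial\Sigma}\|\tau\|_\Pi\,ds .
\end{equation}
\end{proposition}

\begin{proof}
Since the square root is subadditive, we may assume that $\Sigma$ is connected. Both sides are continuous in the $C^2$ topology, so we may also assume that the immersion has the property of Lemma~\ref{lem:central}. This property is invariant under translations, because $\cL$ vanishes on linear functions. We choose the origin as in Lemma~\ref{lem:sphere}.

If $\lambda$ is any finite measure with $\lambda\geq\lambda_0+\lambda_1$, Lemma~\ref{lem:sphere} applies to $\lambda+e_\eps$. Letting $\eps\to0$, we obtain \eqref{eq:sphere} for $\lambda$.

For the Euclidean norm we take $\lambda=\lambda_0+\lambda_1$. The center of the smallest ball containing $K$ belongs to $K$, so $h_K\geq0$. For a general norm we take $\lambda=\lambda_0+\lambda_1+\frac12\check\lambda_1$, where $\check\lambda_1$ is the image of $\lambda_1$ under $u\mapsto-u$, and we use $h_K(u)+h_K(-u)\geq0$. In both cases \eqref{eq:area} gives
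$$2\int_\Sigma\om\,dA\leq\int h_K\,d\lambda\leq\frac1{6\vol(B)}\left(\int F\,d\lambda_0+c_B\int F\,d\lambda_1\right)^2 .$$
By \eqref{eq:mass}, this is \eqref{eq:boundary}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequality is the case $\partial\Sigma=\emptyset$ of Proposition~\ref{prop:boundary}, and $x_0+r\,\partial B$ gives equality.

Conversely, assume that $M^2=12\vol(B)P$, where $M=\int|H|\om\,dA$ and $P=\int\om\,dA$. Applying the inequality to each component shows that $\Sigma$ is connected. The open set $U=\{H\neq0\}$ is not empty, and on it we choose $\nu$ so that $H>0$. The operator $A(\nu)\,d\nu$ is diagonalizable, with real eigenvalues $\kappa_1,\kappa_2$. For a variation with normal speed $\varphi\in C_c^\infty(U)$, the first variation formulas \cite{Rei} read
$$\delta P=\int H\varphi\,dA,\qquad\delta M=2\int\kappa_1\kappa_2\,\varphi\,dA .$$
Since $\Sigma$ minimizes $M^2-12\vol(B)P$, we get $\kappa_1\kappa_2=cH$ on $U$, with $c=3\vol(B)/M$. As $H^2\geq4\kappa_1\kappa_2$, it follows that $H\geq4c$ on $U$. So $U$ is also closed, and $U=\Sigma$. Now
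$$M\geq4cP=\frac{12\vol(B)P}{M}=M .$$
Hence $H=4c$ and $\kappa_1=\kappa_2=2c$ everywhere. This means that $\nabla F(\nu)-2c\,x$ is constant. Since $\nabla F(\nu)\in\partial B$, the immersion $x$ is a covering of a translate of $(2c)^{-1}\partial B$, and therefore a diffeomorphism onto it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:width}]
By continuity we may assume \eqref{eq:central}, with $\lambda_1=0$. Since $\cL$ is symmetric and $\cL F>0$,
$$6V(K,B,B)=\int h_K\,\cL F\leq\int p_\eps\,\cL F=\int F\,\cL p_\eps\leq\int F\,d\lambda_0+\eps\max_{S^2}F .$$
Let $\eps\to0$ and use \eqref{eq:mass}. In the Euclidean case the left hand side is $2\int h_K=4\pi w(K)$. Finally, $K$ strictly contains a segment of length $\diam(K)$, whose mean width is $\frac12\diam(K)$.
\end{proof}

\section{Deriving Sobolev and GN inequalities on surfaces}
We first pass from sets to functions.

\begin{proof}[Proof of Theorem~\ref{thm:Sob}]
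For almost every $t>0$, the set $\Sigma_t=\{|f|\geq t\}$ is empty or a compact surface with smooth boundary, along which $\tau=\pm\nu\times\nabla f/|\nabla f|$. Since $|f|=\int_0^\infty\mathbf 1_{\Sigma_t}\,dt$, the triangle inequality in $L^2$ gives
$$\left(\int_\Sigma f^2\om\,dA\right)^{\frac12}\leq\int_0^\infty\left(\int_{\Sigma_t}\om\,dA\right)^{\frac12}dt .$$
Apply \eqref{eq:boundary} to $\Sigma_t$ and integrate in $t$. The curvature term becomes $\int|Hf|\om\,dA$. By the coarea formula,
$$\int_0^\infty\int_{\partial\Sigma_t}\|\tau\|_\Pi\,ds\,dt=\int_\Sigma\|\nu\times\nabla f\|_\Pi\,dA .$$
This proves \eqref{eq:Sob}.
\end{proof}

For simplicity we state the consequences for the Euclidean norm. We write $\|f\|_r=(\int_\Sigma|f|^r\,dA)^{1/r}$ for $r>0$. In this section $p>1$ is an exponent and $q=p/(p-1)$.

\begin{proposition}\label{prop:GN}
Let $\Sigma$ be a surface without boundary and let $f\in C_c^\infty(\Sigma)$.

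\noindent(i) For every $\gamma>1$, we have the GN inequality
\begin{equation}\label{eq:GN}
4\sqrt\pi\,\|f\|_{2\gamma}^\gamma\leq\big(\|Hf\|_p+\pi\gamma\|\nabla f\|_p\big)\,\|f\|_{(\gamma-1)q}^{\gamma-1}.
\end{equation}

\noindent(ii) If $p<2$, we have the Sobolev inequality
$$4\sqrt\pi\,\|f\|_{\frac{2p}{2-p}}\leq\|Hf\|_p+\frac{\pi p}{2-p}\,\|\nabla f\|_p .$$

\noindent(iii) If $\|f\|_p=1$, we have the $L^p$-logarithmic Sobolev inequality
$$\int_\Sigma|f|^p\ln(|f|^p)\,dA\leq2\ln\frac{\|Hf\|_p+\pi p\,\|\nabla f\|_p}{4\sqrt\pi}.$$

\noindent In each case equality holds for constant functions on round spheres, so the coefficient of $\|Hf\|_p$ is optimal.
\end{proposition}

\begin{proof}
By approximation, \eqref{eq:SobE} holds for the $C^1$ function $|f|^\gamma$. H\"older's inequality then gives (i). For (ii), take $\gamma=p/(2-p)$, for which $(\gamma-1)q=2\gamma$. For (iii), take $\gamma=p$, for which $(\gamma-1)q=p$, and use Jensen's inequality $\int|f|^p\ln(|f|^p)\leq\ln\int|f|^{2p}$. On a sphere of radius $r$ we have $H=2/r$ and $|\Sigma|=4\pi r^2$, and every step is an equality when $f$ is constant.
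\end{proof}

\section{A generalization to higher dimensions}
In this section the norm is Euclidean, $\Sigma=\partial\Om\subset\R^{n+1}$, $\nu$ is the outer normal and $K$ is the convex hull of $\Sigma$. Under the assumptions of Theorem~\ref{thm:AF} every saddle merges two components. The differential inequality of Lemma~\ref{lem:central} then becomes an identity, and the auxiliary function $g$ is not needed.

\begin{proof}[Proof of Theorem~\ref{thm:AF}]
The coefficients of the polynomial $\prod_i(t+\kappa_i)$, where the $\kappa_i$ are the principal curvatures, change sign at most once. By Descartes' rule, at most one $\kappa_i$ is negative.

Let $\xi\in S^n$ be such that $\pm\xi$ are regular values of $\nu$, and put
$$p(\xi)=\sum_{\nu(y)=\xi}\sign E_n(y)\ y\cdot\xi .$$
By Sard's theorem and the area formula, $p\in L^1(S^n)$. As $a$ decreases, the homotopy type of $\overline\Om\cap\{y\cdot\xi\geq a\}$ changes only at the points where $\nu(y)=\xi$. At such a point one attaches a cell whose dimension is the number of negative principal curvatures. It is a $0$-cell if $E_n(y)>0$ and a $1$-cell if $E_n(y)<0$. Attaching such cells never lowers the first Betti number, and this number is zero at the end. So every $1$-cell joins two different components. As in \eqref{eq:pgeqh}, we obtain
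\begin{equation}\label{eq:ph}
p\geq h_K\quad\text{almost everywhere on }S^n.
\end{equation}

Let $\lambda\geq0$ be the image of the measure $nE_{n-1}\,dA$ under $\nu$. We claim that
\begin{equation}\label{eq:identity}
(\Delta+n)p=\lambda\quad\text{in the sense of distributions on }S^n.
\end{equation}
Indeed, let $\varphi\in C^\infty(S^n)$ be extended to a $1$-homogeneous function, and put $\zeta=\nabla\varphi(\nu)$. Then $\zeta\cdot\nu=\varphi(\nu)$, the differential $d\zeta=D^2\varphi(\nu)\,d\nu$ takes values in the tangent space, and $\tr D^2\varphi=(\Delta+n)\varphi$ on $S^n$. Stokes' theorem for the $(n-1)$-form $\det(y,\zeta,d\nu,\dots,d\nu)$ gives
$$\int_\Sigma\det(y,d\zeta,d\nu,\dots,d\nu)=\int_\Sigma\det(\zeta,dy,d\nu,\dots,d\nu),$$
that is,
$$\int_\Sigma(y\cdot\nu)\,\big((\Delta+n)\varphi\big)(\nu)\,E_n\,dA=n\int_\Sigma\varphi(\nu)\,E_{n-1}\,dA .$$
By the area formula this is \eqref{eq:identity}.

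Let $p_j$, $h_j$ and $\lambda_j$ be the regularizations of $p$, $h_K$ and $\lambda$ by a smooth nonnegative approximate identity on $SO(n+1)$. By \eqref{eq:ph} and \eqref{eq:identity}, $p_j\geq h_j$ and $(\Delta+n)p_j=\lambda_j\geq0$. The first nonzero eigenvalue of $-\Delta$ on $S^n$ is $n$, so
$$\int h_j\lambda_j\leq\int p_j\,(\Delta+n)p_j\leq\frac n{|S^n|}\left(\int p_j\right)^2=\frac{\lambda(S^n)^2}{n|S^n|}.$$
We let $j\to\infty$ and use the Hsiung--Minkowski formula $\int E_{n-2}\,dA=\int E_{n-1}\,y\cdot\nu\,dA$. This gives
$$n\int_\Sigma E_{n-2}\,dA\leq\int h_K\,d\lambda\leq\frac n{|S^n|}\left(\int_\Sigma E_{n-1}\,dA\right)^2,$$
which is \eqref{eq:AF}.
\end{proof}

\end{document}
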